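\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.8in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\CC}{\mathcal C}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\title{Stable differentiable quasi-periodic cocycles\\ are almost reducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that an infinitely differentiable $SL(2,\R)$ cocycle over an irrational rotation of the circle is almost reducible or is a limit of non-uniformly hyperbolic cocycles. This answers, for one frequency, a question of Fayad and Krikorian. Under a Diophantine condition the two cases exclude each other, and a cocycle of polynomial growth is either almost reducible or smoothly conjugated to a trigonometric polynomial.
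\end{abstract}

\section{Introduction}

Let $\alpha\in\R^d$ be such that $1,\alpha_1,\dots,\alpha_d$ are rationally independent, and let $\T^d=\R^d/\Z^d$. A map $A:\T^d\to SL(2,\R)$ defines the \textit{cocycle}
\[A_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta),\qquad A_0=I,\qquad A_{-n}(\theta)=A_n(\theta-n\alpha)^{-1},\]
whose \textit{Lyapunov exponent} is $L(A)=\lim\frac1n\int\log\|A_n\|\,d\theta$.

\begin{remark}
The frequency $\alpha$ is fixed throughout. Cocycles are of class $\CC^\infty$, and limits and neighbourhoods refer to the $\CC^\infty$ topology.
\end{remark}

\noindent The cocycle is \textit{uniformly hyperbolic} (UH) if it has a continuous invariant splitting $E^u\oplus E^s$ into an exponentially expanded and an exponentially contracted line. It is \textit{non-uniformly hyperbolic} (NUH) if it is not UH and $L(A)>0$. It has \textit{polynomial growth} if $\|A_n(\theta)\|\le Cn^b$ for some $C,b$, all $n\ge1$ and all $\theta$.

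\medskip\noindent A \textit{conjugation} is a smooth map $Z:\R^d\to SL(2,\R)$ which is $\Z^d$-periodic up to sign, so a period doubling is allowed. The cocycle is \textit{almost reducible} if there are conjugations $Z^j$ such that
\[Z^j(\theta+\alpha)A(\theta)Z^j(\theta)^{-1}=B^j+F^j(\theta),\]
where $(B^j)$ is a convergent sequence of constant matrices and $F^j\to0$. We call it \textit{strongly almost reducible} if in addition
\begin{equation}\label{strong}
\lim_{j\to\infty}\|Z^j\|_{\CC^r}^m\|F^j\|_{\CC^r}=0,\qquad\forall r,m\in\N .
\end{equation}

Condition \eqref{strong} is the one used by Chatal, Chavaudret and Eliasson \cite{CCE}. Working in continuous time, in any dimension and with a Diophantine frequency, they show that a real cocycle which satisfies it with complex conjugations also satisfies it with real ones, after a period doubling. There almost reducibility is a hypothesis. It is natural to ask \textit{which} smooth cocycles have this property.

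Fayad and Krikorian proposed an answer in their ICM address. They call a cocycle \textit{stable} if it is not a limit of NUH cocycles, and they ask whether stable cocycles are almost reducible \cite[Question 31]{FK18}. We prove that this is so for one frequency.

\begin{theorem}\label{main}
Let $d=1$. For every irrational $\alpha$, every stable cocycle is almost reducible. More precisely:
\begin{itemize}
\item[$(i)$] if $\alpha$ is Diophantine, then stability, almost reducibility and strong almost reducibility are equivalent;
\item[$(ii)$] if $\alpha$ is not Diophantine, then a cocycle is stable if and only if it is UH.
\end{itemize}
\end{theorem}

\noindent For Diophantine $\alpha$, the almost reducible cocycles are therefore exactly those outside the closure of the NUH ones. No closeness to a constant is assumed. The theorem rests on the two following results.

\begin{theorem}\label{growth}
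Let $d\ge1$. Every stable cocycle has a neighbourhood $\mathcal U$ for which there are constants $C,\nu,b>0$ such that
\[|L(A)-L(A')|\le C\|A-A'\|_{\CC^0}^\nu,\qquad\forall A,A'\in\mathcal U,\]
and such that $\|A_n\|_{\CC^0}\le Cn^b$ for all $n\geq 1$ whenever $A\in\mathcal U$ is not UH.
\end{theorem}

\begin{theorem}\label{class}
Let $d=1$, let $\alpha$ be Diophantine and let $A$ have polynomial growth. Then exactly one of the following holds:
\begin{itemize}
\item[$(i)$] $A$ is strongly almost reducible;
\item[$(ii)$] $A$ is conjugated to a trigonometric polynomial $P:\T\to SL(2,\R)$ such that, for some integer $j\ge1$, $L(P(\cdot+iy))=2\pi j|y|$ for all $y\in\R$.
\end{itemize}
In case $(ii)$, $A$ is not stable.
\end{theorem}

\noindent For $d\ge2$ we prove only Theorem \ref{growth}, and we do not settle the question of Fayad and Krikorian.

\bigskip

For \textit{analytic} one-frequency cocycles, almost reducibility is described by Avila's global theory \cite{A15} and by his proof of the almost reducibility conjecture \cite{A10,A23} (see also \cite{Ge}). That theory studies the function $y\mapsto L(A(\cdot+iy))$ and uses the continuity of $L$. For smooth cocycles this function is not defined, and $L$ is discontinuous \cite{WY}.

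In the smooth class, almost reducibility is known near constants for Diophantine frequencies \cite{FK09,Ch12,CCYZ}, following Eliasson's analytic theorem \cite{E92}. The global reducibility results known to us are obtained by renormalization. They concern bounded cocycles, cocycles measurably conjugated to rotations, or almost every parameter of a family \cite{K04,AK06,FK09,AK15}. Theorem \ref{class} applies to every cocycle of polynomial growth, whatever its rotation number. Part $(ii)$ of Theorem \ref{main} should be compared with work of Avila and Krikorian, reported in \cite{FK18}, according to which almost reducibility near constants does not hold uniformly in the frequency in the smooth class.

\subsection{A few words about the proof}

Suppose that the two directions of a UH cocycle come very close somewhere. A rotation supported in a tiny ball brings them much closer and hardly changes $L$. Repeating this gives a NUH cocycle. Near a stable cocycle, $L$ is therefore bounded by a power of the smallest angle, and Theorem \ref{growth} follows (section \ref{s2}). Obtaining NUH cocycles as limits of UH ones is an idea of Millionshchikov and Vinograd, which also appears in \cite{H83}. For Liouville frequencies, a perturbation at a good rational approximation contradicts the polynomial bound (section \ref{s3}).

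Polynomial growth makes the errors of analytic approximation harmless. In section \ref{s4} we use this to define a number, the \textit{type}, which replaces Avila's acceleration. Almost analytic extensions were used for cocycles in \cite{AK15}.

When the type is zero, a matrix factorization brings the cocycle close to a rotation, and we deduce strong almost reducibility (section \ref{s5}). When it is positive, the extension is hyperbolic off the real axis with polynomial estimates. It then preserves a complex structure, which we extend to a vector bundle on the Riemann sphere, in the spirit of Birkhoff's work on $q$-difference equations \cite{B13}. This gives the trigonometric polynomial. We perturb it following the strategy that \cite{A15} uses for critical energies (section \ref{s6}).

\subsection{Notations and known results}

We use the operator norm, so $\|M^{-1}\|=\|M\|$ on $SL(2,\C)$. We write $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $R_t=e^{tJ}$, and $\rho(M)$ is the spectral radius. For $d=1$ we put $z=\theta+iy$. The \textit{line $y$} is $\{\Im z=y\}$, and $\|\cdot\|_w$ is the supremum on $|\Im z|\le w$. The notation $O(h^\infty)$ means $O(h^p)$ for every $p$.

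The number $\alpha$ is \textit{Diophantine} if $\operatorname{dist}(k\alpha,\Z)\ge\kappa|k|^{-\tau}$ for all $k\ne0$, with $\kappa>0$ and $\tau\ge1$. In that case, for small $w$, any $w^{-\tau-1}$ consecutive points of an orbit meet every interval of length $w/2$.

We recall some standard facts, valid for $SL(2,\C)$ cocycles. The exponent $L$ is upper semicontinuous in $\CC^0$ and is subharmonic in holomorphic families. Uniform hyperbolicity is $\CC^0$-open and follows from the existence of a strictly invariant cone field. For UH cocycles, let $\Pi$ be the projection onto $E^u$ along $E^s$. It is continuous in $A$, and it is smooth, or holomorphic, in $\theta$ and in parameters whenever $A$ is. Moreover $L$ is real analytic there, with
\begin{equation}\label{dL}
\frac d{ds}L(Ae^{sX})_{|s=0}=\Re\int\Tr(\Pi X)\,d\theta .
\end{equation}
Taking adjugate matrices gives
\begin{equation}\label{adj}
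\|A_n(\theta)(I-\Pi(\theta))\|=\|(A_{-n}\Pi)(\theta+n\alpha)\|=\frac{\|\Pi(\theta+n\alpha)\|}{\|A_n|_{E^u(\theta)}\|}.
\end{equation}

We also use three theorems, for $d=1$.
\begin{itemize}
\item[(G)] \cite{A15} If $M$ is holomorphic in a strip with values in $SL(2,\C)$, then $y\mapsto L(M(\cdot+iy))$ is convex and piecewise affine, with slopes in $2\pi\Z$. If it is positive and affine near $y$, then $M$ is UH on the line $y$. On a UH line the slope is $-2\pi$ times the winding number of the multiplier on $E^u$, so it is unchanged by small perturbations.
\item[(D)] \cite{A11} Cocycles with $L>0$ are dense in $\CC^\infty(\T,SL(2,\R))$.
\item[(K)] \cite{Ch12,CCYZ} If $\alpha$ is Diophantine, each constant matrix has a neighbourhood in which every cocycle has continuous conjugates converging uniformly to a constant. This is used only to show that almost reducible cocycles are stable.
\end{itemize}

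\section{Growth of stable cocycles}\label{s2}

In this section $d$ is arbitrary and there is no arithmetical condition.

\subsection{Lemmas on monotone perturbations}

For a real UH cocycle let $u(\theta),s(\theta)\in\R/\pi\Z$ be the directions of $E^u,E^s$, and let $\psi(\theta)\in(0,\pi)$ represent $s-u$.

\begin{lemma}\label{mono}
Let $\chi\ge0$ and suppose that $AR_{t\chi}$ is UH for $t$ in an interval. Then, a dot denoting $\partial_t$,
\[\dot u\ge0,\qquad\dot s\le-\chi,\qquad\dot L=-\int\chi\cot\psi\,d\theta .\]
If $\chi>0$, then $\dot u>0$.
\end{lemma}

\begin{proof}
For $v=u$ or $v=s$, differentiating the invariance relation gives
\[\dot v(\theta+\alpha)=c_v(\theta)\big(\dot v(\theta)+\chi(\theta)\big),\]
where $c_v>0$ is the derivative of the projective action at $v$. Along orbits, the products of $c_u$ and of $c_s^{-1}$ decay exponentially. Iterating backward for $u$ and forward for $s$ gives the inequalities. The last formula is \eqref{dL}, since $\Tr(\Pi J)=-\cot\psi$.
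\end{proof}

\begin{lemma}\label{cone}
Let $\chi\ge1$ and suppose that $AR_{t\chi}$ is UH for all $|t|\le\eps$. Then
\begin{itemize}
\item[$(i)$] $Ae^X$ is UH for all $X:\T^d\to sl(2,\R)$ with $\|X\|_{\CC^0}<\eps$;
\item[$(ii)$] $\|A_n(\theta)\|\ge\eps e^{\eps(n-1)}$ for all $\theta$ and $n\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma(\theta)$ be the arc swept by $u_t(\theta)$, $|t|\le\eps$. For suitable lifts, Lemma \ref{mono} gives
\[u_{-\eps}<u_\eps<s_\eps\le s_{-\eps}-2\eps\chi<u_{-\eps}+\pi-2\eps\chi .\]
Hence the arc $\Gamma^+$, obtained by extending $\Gamma$ by $\eps\chi$ on both sides, has length less than $\pi$. The matrix $A(\theta)$ maps $\Gamma^+(\theta)$ onto $\Gamma(\theta+\alpha)$. Since $e^X$ moves directions by at most $\|X\|$, the cone field $\Gamma$ is strictly invariant under $Ae^X$. This proves $(i)$.

The Hilbert metric of an arc $(a,b)$ has density $\varrho(x)=\cot(x-a)+\cot(b-x)$, and projective maps between arcs are isometries. When both ends move outward at unit speed, $\dot\varrho\le-2\varrho$, because $1+\cot^2\ge2\cot$. So in the interior of $\Gamma$,
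\[\varrho_{\Gamma^+}\le e^{-2\eps}\varrho_\Gamma,\qquad\varrho_{\Gamma^+}\le2/\eps,\qquad\varrho_\Gamma\ge2\cot(|\Gamma|/2)\ge2\eps .\]
The projective derivative of $A_n(\theta)$ at a unit vector $v$ inside $\Gamma(\theta)$ is thus at most $\eps^{-2}e^{-2\eps(n-1)}$. It equals $|A_n(\theta)v|^{-2}$.
\end{proof}

\subsection{Construction of a non-uniformly hyperbolic cocycle}

Let $a(A)\in(0,\frac\pi2]$ be the smallest angle between $E^u$ and $E^s$, so that $\|\Pi\|_{\CC^0}=1/\sin a(A)$.

\begin{proposition}\label{nuh}
For each $r\ge1$ there is $a_*>0$ with the following property. If $A$ is UH, $a=a(A)\le a_*$ and $L(A)\ge a^{1/(3r)}$, then $AR_\varphi$ is NUH for some $\varphi\in\CC^\infty(\T^d,\R)$ with $\|\varphi\|_{\CC^r}\le a^{1/3}$.
\end{proposition}

\begin{proof}
After conjugating by a reflection we may assume that $a=\min\psi$. Put
\[a_k=a^{2^k},\qquad\delta_k=4^{-k}a^{1/(2r)},\qquad A^0=A.\]
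Suppose that $A^k$ is UH and that $\min\psi=a_k$, the minimum being attained at $\theta_k$. Take $\chi_k\ge0$ supported in a cube $U_k$ of side $\delta_k$, with $\chi_k(\theta_k)=1$ and $\|\chi_k\|_{\CC^l}\le C_l\delta_k^{-l}$ for all $l$. Let $[0,t_k)$ be the maximal interval on which $A^kR_{t\chi_k}$ is UH with $\min\psi>a_{k+1}$. By Lemma \ref{mono}, $\dot\psi\le-\chi_k$. Hence $t_k\le a_k$, and
\[\dot L\ge-\int\frac{\chi_k}{\psi}\,d\theta\ge\int_{U_k}\frac{\dot\psi}{\psi}\,d\theta .\]
Let $A^{k+1}=A^kR_{t_k\chi_k}$. Integrating in $t$ and using upper semicontinuity at $t_k$, we get
\[L(A^{k+1})\ge L(A^k)-\delta_k\log(\pi/a_{k+1}).\]
The total loss is at most $4a^{1/(2r)}\log(\pi/a)$, which is less than $L(A)/2$ if $a_*$ is small. So if $A^{k+1}$ is not UH, it is NUH and we stop. Otherwise it has $\min\psi=a_{k+1}$, and we continue.

The series $\varphi=\sum t_k\chi_k$ converges in every $\CC^l$, and $\|\varphi\|_{\CC^r}\le C_ra^{1/2}\le a^{1/3}$. If the process never stops, then $L(AR_\varphi)\ge L(A)/2$ by upper semicontinuity. The limit is not UH, because $a_k\to0$.
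\end{proof}

\subsection{Proof of Theorem \ref{growth}}

\paragraph{H\"older continuity.}
Some $\CC^r$-ball around the given stable cocycle contains no NUH cocycle. By Proposition \ref{nuh}, the UH cocycles of a smaller ball satisfy $L\le Ca^{1/(3r)}$, that is, $\|\Pi\|_{\CC^0}\le CL^{-3r}$. The other cocycles of this ball have $L=0$. In particular $L$ is continuous there.

Join two cocycles $A$ and $A'=Ae^X$ of a still smaller ball by the path $Ae^{sX}$. Where $L>0$, \eqref{dL} gives $|\partial_sL|\le C\|X\|_{\CC^0}L^{-3r}$. Hence $L^{3r+1}$ is Lipschitz for the $\CC^0$ norm, and $L$ is H\"older with exponent $\nu=1/(3r+1)$.

\paragraph{A bound in measure.}
Let $A$ be in a small neighbourhood and not UH. For real $t$ we have $L(AR_t)\le C\min(1,|t|^\nu)$. The function $L(AR_t)-\Im t$ is subharmonic and bounded above in the upper half-plane. Comparison with the Poisson integral gives
\[L(AR_{i\eta})\le C\eta^\nu,\qquad0<\eta\le1 .\]
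The Hermitian form $\mathcal Q(v)=\langle iJv,v\rangle$ is preserved by $SL(2,\R)$, and
\[\mathcal Q(R_{i\eta}v)=\cosh(2\eta)\mathcal Q(v)+\sinh(2\eta)|v|^2 .\]
So $AR_{i\eta}$ is UH, with $E^u$ inside the cone $\mathcal Q>0$. Take $v_0\in E^u(\theta)$ with $\mathcal Q(v_0)=1$, and let $v_k$ be its orbit under $AR_{i\eta}$. Then
\[\mathcal Q(v_{n+1})\ge1+2\eta\sum_{k\le n}|v_k|^2,\qquad\int\log\mathcal Q(v_{n+1})\,d\theta=2(n+1)L(AR_{i\eta}).\]
Fix a small absolute constant $c>0$. Outside a set of $\theta$ of measure at most $Cn\eta^\nu$, we have $\eta\sum_{k\le n}|v_k|^2\le c$.

Let $W_k$ be the real matrix with columns $\Re v_k,\Im v_k$. Its determinant has modulus $\mathcal Q(v_k)/2\ge\frac12$, so $\|W_k^{-1}\|\le2|v_k|$ and
\[W_{k+1}=A(\theta+k\alpha)W_k\big(I+O(\eta|v_k|^2)\big).\]
Outside the exceptional set, it follows that $\|A_n(\theta)\|\le C|v_n||v_0|\le C/\eta$. Thus
\begin{equation}\label{meas}
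\operatorname{Leb}\{\theta:\|A_n(\theta)\|>\lambda\}\le Cn\lambda^{-\nu},\qquad\forall\lambda>0,\ n\ge1 .
\end{equation}

\paragraph{The uniform bound.}
Fix an integer $l\ge\max(d,4d/\nu)$ and shrink the neighbourhood so that it is bounded in $\CC^l$. Let $\lambda=\max_{1\le k\le n}\|A_k\|_{\CC^0}$, attained at $k$. By Jackson's theorem and Lemma \ref{pert}, there is a trigonometric polynomial $P$ of degree $D\le C(n\lambda^2)^{1/l}$ with $\|P_k-A_k\|_{\CC^0}\le\lambda/10$. The product $P_k$ has degree at most $nD$. By Bernstein's inequality, $\|A_k\|>\lambda/2$ on a ball of radius $c/(nD)$. Now \eqref{meas} gives $(nD)^{-d}\le Cn\lambda^{-\nu}$, hence $\lambda^{\nu/2}\le Cn^{d+2}$.\qed

\section{Liouville frequencies}\label{s3}

From now on $d=1$.

\begin{proposition}\label{liou}
If $\alpha$ is not Diophantine, every stable cocycle is UH.
\end{proposition}

\begin{proof}
Suppose that $A$ is stable and not UH. Let $\mathcal U$ be an open $\CC^r$-ball around $A$, $r\ge1$, which contains no NUH cocycle and is given by Theorem \ref{growth}. Increasing $b$, we may assume that the cocycles of $\mathcal U$ which are not UH have all products of length at most $n$ bounded by $n^b$, for $n\ge2$.

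By (D) there are UH cocycles $A'$ arbitrarily close to $A$. By Lemma \ref{cone}$(i)$, $A'R_t$ fails to be UH for some small $t$. Replace $A$ by $A'R_t$ for the least such $|t|$. Then $A\in\mathcal U$ is not UH, while $AR_t$ is UH for all small $t$ of one sign, say $t>0$.

Let $q\to\infty$ along denominators of reduced fractions with $\operatorname{dist}(q\alpha,\Z)=O(q^{-\infty})$. Call a cocycle $M$ \textit{near} if $\|M-A\|_{\CC^r}\le q^{-1/2}$ and $\|M-A\|_{\CC^0}\le q^{-2b-2}$. By Lemma \ref{pert}, its products of length at most $q$ are bounded by $2q^b$. So $M_q$ is $q^{O(1)}$-Lipschitz, and for each fixed $p$,
\begin{equation}\label{slow}
M_q(\theta+kq\alpha)=M_q(\theta)+O(q^{-\infty}),\qquad0\le k\le q^{p+1}.
\end{equation}
For a fixed integer $p$ and large $q$, every near cocycle $M$ has the following two properties.

(a) \textit{If $\rho(M_q(\theta))\le\exp(q^{-p})$ for some $\theta$, then $MR_t$ is not UH for some $|t|\le q^{-p}$.}

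Indeed, the powers $M_q(\theta)^k$, $k\le q^p$, have norm $q^{O(1)}$. By \eqref{slow} and Lemma \ref{pert}, so has $M_{q^{p+1}}(\theta)$. This is incompatible with Lemma \ref{cone}$(ii)$ for $\eps=q^{-p}$.

(b) \textit{If $M$ is not UH, then $\rho(M_q(\theta))\le\exp(q^{-p})$ for all $\theta$.}

Indeed, the matrices $M_{kq}(\theta)$, $k\le q^{p+1}$, have norm $q^{O(1)}$. By the same comparison, so has the $q^{p+1}$-th power of $M_q(\theta)$.

Fix $p$ large compared with $b$ and $r$. By (a), the matrix $(AR_{2q^{-p}})_q(0)$ is hyperbolic. By Lemma \ref{pert},
\[|\Tr A_q(0)|\ge2-q^{3b+2-p}.\]
Take $\chi$ supported in $|\theta|\le\frac1{4q}$, with $\chi(0)=1$ and $\|\chi\|_{\CC^r}\le Cq^r$. Put
\[\eta=q^{-2b-r-3},\qquad M^\pm=A\,\diag(e^{\pm\eta\chi},e^{\mp\eta\chi}).\]
The support of $\chi$ avoids the points $k\alpha$, $0<k<q$, and the points $\frac1{2q}+k\alpha$, $0\le k<q$. Therefore the mean of the two traces $\Tr M^\pm_q(0)$ is $\cosh\eta\,\Tr A_q(0)$. One of the two cocycles, say $M$, thus satisfies
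\[|\Tr M_q(0)|\ge2+\eta^2/2,\qquad M_q(\tfrac1{2q})=A_q(\tfrac1{2q}).\]
By (b) for $A$ and (a) for $M$, the cocycle $MR_t$ is not UH for some $|t|\le q^{-p}$. It is near, and $|\Tr(MR_t)_q(0)|\ge2+\eta^2/4$ by Lemma \ref{pert}. This contradicts (b).
\end{proof}

\section{The type of a cocycle of polynomial growth}\label{s4}

In sections \ref{s4} to \ref{s6}, $\alpha$ is Diophantine and $\|A_n\|_{\CC^0}\le Cn^b$ with $b\ge1$. An exponent $p$ will often be arbitrary. The constants $C,C_1,\dots$ never depend on it, but the required smallness of $h$ may.

\subsection{Analytic approximation}

Fix an almost analytic extension $\hat A$ of $A$. This is a smooth $SL(2,\C)$-valued map on a strip around $\T$, with $\hat A(\bar z)=\overline{\hat A(z)}$, such that $\bar\partial\hat A$ vanishes to infinite order on $\T$.

For small $h>0$, truncate the Fourier series of $A$ at degree $1/h$ and divide by the square root of the determinant. The resulting cocycle $A^h$ is real on $\T$ and holomorphic near $|y|\le h$. Each derivative of the truncation is bounded on this strip, uniformly in $h$. So Taylor's formula in $y$ gives
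\begin{equation}\label{approx}
\|A^h-\hat A\|_h=O(h^\infty),\qquad\|A^h-A\|_{\CC^r}=O(h^\infty)\quad\forall r .
\end{equation}
Put
\[F^h(n,y)=\log\sup_\theta\|A^h_n(\theta+iy)\|,\qquad L^h(y)=L(A^h(\cdot+iy)),\]
and define $\hat F$ in the same way from $\hat A$. The function $F^h$ is subadditive in $n$. Both $F^h$ and $L^h$ are even and convex in $y$.

Lemma \ref{pert} gives $F^h(n,0)\le b\log n+C$ for $n\le h^{-p}$. By subadditivity,
\[F^h(n,0)\le b\log n+C+nO(h^\infty)\qquad\forall n\geq 1.\]
In particular $L^h(0)=O(h^\infty)$. By convexity, for $0\le y\le y_1\le h$,
\begin{equation}\label{convex}
F^h(n,y)\le\frac y{y_1}F^h(n,y_1)+b\log n+C+nO(h^\infty).
\end{equation}

\subsection{Definition and properties of the type}

\begin{definition}
A number $\lambda>0$ is \textit{admissible} if there are a constant $K$ and arbitrarily small $y>0$ such that
\begin{equation}\label{adm}
\hat F(n,y)\le K\log(1/y)+\lambda ny,\qquad\forall n\ge1 .
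\end{equation}
The \textit{type} $\phi$ of $A$ is the infimum of the admissible numbers.
\end{definition}

\begin{lemma}\label{type}
The type is finite. For all $p$ and $\delta>0$, if $h$ is small and $h^p\le y\le h$, then
\begin{align}
F^h(n,y)&\le(\phi+\delta)ny+3b\log(1/y),&&\forall n\ge1,\label{up}\\
F^h(n,y)&\ge(\phi-\delta)ny,&&1\le n\le h^{-p}.\label{low}
\end{align}
\end{lemma}

\begin{proof}
Suppose that \eqref{adm} holds on the line $h$, where $h$ is small in terms of $K$. By \eqref{approx} and Lemma \ref{pert}$(ii)$, it holds for $A^h$ with $\lambda+O(h^\infty)$ in place of $\lambda$. Let $h^4\le y\le h^2$. We apply \eqref{convex}, use $\log n\le2\log(1/y)+ny^2$, and return to $\hat A$ by Lemma \ref{pert}$(ii)$. This gives \eqref{adm} on the line $y$, with the constants $3b$ and $\lambda+h$.

Repeating the argument from $h^2,h^4,\dots$, we obtain \eqref{adm} on \textit{all} lines $0<y\le h^2$, with the constants $3b$ and $\lambda+2h$. We may start from $K=0$ and $\lambda=C/h$, so $\phi<\infty$. Starting instead from an admissible $\lambda$ close to $\phi$, and passing to $A^h$ once more, we get \eqref{up}.

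Suppose that \eqref{low} fails for a sequence $h\to0$, with certain $n$ and $y$. Then $\phi>\delta$, and subadditivity gives $F^h(k,y)\le(\phi-\delta)ky+Cn$ for all $k$. On the line $y'=y/n\ge h^{2p}$, \eqref{convex} gives
\[F^h(k,y')\le(\phi-\delta)ky'+b\log k+C+kO(h^\infty).\]
As above, this makes $\phi-\delta/2$ admissible, which is absurd.
\end{proof}

\section{Cocycles of type zero}\label{s5}

\subsection{A normal form lemma}

We use the Wiener--Masani theorem \cite{WM}, carried by a conformal map from the disc to a strip of $\C$. Let $H$ be a Hermitian matrix function on the boundary of the strip, with $cI\le H\le CI$ for some $c,C>0$. Then $H=Z^*Z$ almost everywhere, for some $Z$ which is bounded and holomorphic in the strip and has a bounded inverse. This $Z$ is unique up to a constant unitary factor on the left.

The next proof combines this with the maximum principle, as in the Dirichlet problem for flat metrics \cite{D92}. It then uses the elimination of non-resonant modes of Hou and You \cite{HY}.

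\begin{lemma}\label{normal}
Let $w$ be small, depending only on $\alpha$, and let $\eps=w^{12\tau+10}$. Let $M$ be a real cocycle, holomorphic near $|y|\le w$, with $\|M_n\|_w\le Ke^{\eps n}$ for all $n\ge0$. Then there are a conjugation $Z$, holomorphic on $|y|\le w^2$, and $B\in SL(2,\R)$ such that
\[\|Z\|_{w^2}\le K/\eps,\qquad\|B\|\le2,\qquad\|Z(\cdot+\alpha)MZ^{-1}-B\|_{w^2}\le e^{-1/w}.\]
\end{lemma}

\begin{proof}
\textbf{Step 1: factorization.} On the lines $\pm w$ put
\[H_0=\sum_{n\in\Z}e^{-4\eps|n|}M_n^*M_n,\qquad H=H_0/\sqrt{\det H_0}.\]
Then $I\le H_0\le CK^2\eps^{-1}I$, and $M^*H_0(\cdot+\alpha)M$ lies between $e^{-4\eps}H_0$ and $e^{4\eps}H_0$. Hence
\[\|H\|\le CK\eps^{-1/2},\qquad M^*H(\cdot+\alpha)M\le e^{8\eps}H .\]
Write $H=Z^*Z$ with $Z(0)$ positive definite. The maximum principle gives $\det Z=1$ and $\|Z\|^2\le CK\eps^{-1/2}$.

We have $H(\bar z)=\overline{H(z)}$ and $H(z+1)=H(z)$. By uniqueness, $Z$ is real on $\R$, and $Z(z+1)=R_\beta Z(z)$ for some $|\beta|\le\pi$. The matrix $\tilde M=Z(\cdot+\alpha)MZ^{-1}$ has norm at most $e^{4\eps}$ on the boundary, hence in the whole strip.

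\textbf{Step 2: closeness to a rotation.} In a unitary basis which diagonalizes the rotations,
\[\tilde M=\begin{pmatrix}f&g\\g^\sharp&f^\sharp\end{pmatrix},\qquad\text{where }f^\sharp(z)=\overline{f(\bar z)},\]
and $f$ is $1$-periodic. On $\R$ we have $|f|^2-|g|^2=1$ and $|f|+|g|\le e^{4\eps}$, so $g=O(\eps)$. By the three lines theorem, $g=O(\sqrt\eps)$ on $|y|\le w/2$. There $ff^\sharp=1+O(\eps)$, and both factors are bounded by $e^{4\eps}$. Thus $\log|f|=O(\eps)$, and $f'/f=O(\eps/w)$ on $|y|\le w/3$.

Replace $Z$ by the periodic map $R_{-\beta z}Z$. The conjugated cocycle becomes $R_\gamma e^F$, with $\gamma\in\R$ constant, $F$ real and $\|F\|_{w/3}\le C\sqrt\eps$. Put $\eta=w^{2\tau+1}$. In the Banach algebra norm $|F|=\sum\|\hat F(k)\|e^{\pi|k|w/2}$ we have $|F|\le C\sqrt\eps/w\le\eta^3$.

\textbf{Step 3: elimination.} Take a basis $E_0=J,E_{\pm1}$ of $sl(2,\C)$ with $R_tE_\sigma R_{-t}=e^{2i\sigma t}E_\sigma$. The operator $\mathcal LY=R_{-\gamma}Y(\cdot+\alpha)R_\gamma-Y$ multiplies the mode $e^{2\pi ikz}E_\sigma$ by $e^{2\pi ik\alpha-2i\sigma\gamma}-1$. Let $\mathcal P$ project on the modes for which this factor has modulus at least $\eta$. It preserves real maps. For $Y$ in its range, the equation
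\[\mathcal P\log\big(R_{-\gamma}e^{Y(\cdot+\alpha)}R_\gamma e^Fe^{-Y}\big)=0\]
reads $\mathcal LY+\mathcal PF+O((|Y|+|F|)^2)=0$. The contraction principle gives a real solution with $|Y|\le C\eta^2$. Conjugating by $e^Y$, we reach $R_\gamma e^G$ with $\mathcal PG=0$ and $|G|\le C\eta^2$.

By the Diophantine condition, for each $\sigma$ at most one mode with $|k|\le w^{-2}$ remains. So these modes are among $(k,\sigma)=(0,0)$ and $\pm(k_*,1)$, for a single $k_*$ with $|k_*|\le w^{-2}$. Conjugation by $R_{-\pi k_*z}$ makes them constant. On $|y|\le w^2$ this conjugation has norm at most $e^\pi$, and the modes with $|k|>w^{-2}$ contribute $O(\eta^2e^{-\pi/(2w)})$.
\end{proof}

\subsection{Almost reducibility}

\begin{proposition}\label{zero}
If $\phi=0$, then $A$ is strongly almost reducible.
\end{proposition}

\begin{proof}
By \eqref{up}, $L^h(h)=o(h)$. So the slopes of $L^h$ on $[0,h/2]$ are $o(1)$, and they vanish by (G). Hence
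\begin{equation}\label{flat}
L^h(y)=L^h(0)=O(h^\infty),\qquad|y|\le h/2 .
\end{equation}

\paragraph{A first bound in the strip.}
Let $w=h/4$, $\eps=w^{12\tau+10}$ and $G(m,y)=\max_{k\le m}F^h(k,y)$. Let $T=2C_*$, where $C_*$ is the integer of Lemma \ref{crit}. Take $m\ge m_0=\lceil1/\eps\rceil$ and $h/4\le y\le h/2-h^2$, and put $\Lambda=G(m,y+h^2)$. We claim that
\begin{equation}\label{drop}
\Lambda\ge m\eps\quad\Longrightarrow\quad G(3Tm,y)\le(3T-1)\Lambda .
\end{equation}
If not, $\log\|A^h_k(z_*)\|>(3T-1)\Lambda$ for some $z_*$ on the line $y$ and some $k\le3Tm$. Necessarily $k>(3T-1)m$, so $\log\|A^h_{3Tm}(z_*)\|\ge(3T-2)\Lambda$. Apply Lemma \ref{crit} on the strip $|\Im z-y|\le h^2$, with $n=Tm$, $\ell=\Lambda/m$ and $K=2\Lambda$. It gives a line on which $L^h\ge\eps/2$, contrary to \eqref{flat}.

Now let $m_i=(3T)^im_0$ and $g_i=G(m_i,h/2-ih^2)/m_i$. We have $g_0\le C$. By \eqref{drop}, $g_{i+1}\le(1-\frac1{3T})g_i$ as long as $g_i\ge\eps$. So $g_i<\eps$ for some $i\le C\log(1/h)$. Since $m_i\le h^{-C}$, subadditivity gives
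\[\|A^h_n\|_w\le\exp(h^{-C})\,e^{\eps n},\qquad\forall n\ge0 .\]

\paragraph{A polynomial bound in a thinner strip.}
Lemma \ref{normal} conjugates $A^h$, on $|y|\le w^2$, to within $e^{-1/w}$ of a constant $B$. The conjugation has norm at most $\exp(h^{-C})$, for a new $C$.

If $\log\rho(B)\ge h^p$, the eigendirections of $B$ make an angle at least $ch^p$. Cones around them then give $L^h(0)\ge h^p/2$, contrary to \eqref{flat}. So $\log\rho(B)\le h^p$, and $\|B^n\|\le Cn$ for $1\le n\le h^{-p}$. By Lemma \ref{pert}, $F^h(n,w^2)\le h^{-C_1}$ for these $n$. With $w'=h^{C_1+3}$, \eqref{convex} yields
\[\|A^h_n\|_{w'}\le Cn^b,\qquad1\le n\le h^{-p}.\]

\paragraph{Conclusion.}
Let $\eps'=(w')^{12\tau+10}$. Use the last bound up to $n=\lceil(\eps')^{-2}\rceil$, and then submultiplicativity. We get $\|A^h_n\|_{w'}\le h^{-C}e^{\eps'n}$ for all $n$. Apply Lemma \ref{normal} again, now with $w'$. By Cauchy's estimates and \eqref{approx}, we obtain $Z^h$ and $B^h$ such that, for every $r$,
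\[\|Z^h\|_{\CC^r}\le C_rh^{-C(r+1)},\qquad\|Z^h(\cdot+\alpha)A(Z^h)^{-1}-B^h\|_{\CC^r}=O(h^\infty).\]
This gives \eqref{strong} along any sequence $h\to0$ for which the bounded family $B^h$ converges.
\end{proof}

\section{Cocycles of positive type}\label{s6}

In this section $\phi>0$.

\subsection{Hyperbolicity with estimates}

\begin{proposition}\label{hyp}
There are $y_0,C>0$ such that $\hat A$ is UH on every line $0<y<y_0$, and on this line
\begin{equation}\label{dich}
\|\hat A_n(I-\Pi)\|,\ \|\hat A_{-n}\Pi\|\le y^{-C}e^{-2ny},\qquad\forall n\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: the type is quantized.} Let $h^p\le y\le h/2$ and let $\delta$ be small. By Lemma \ref{type}, we can apply Lemma \ref{crit} to $A^h$ on the strip $|\Im z-y|\le y/4$, with
\[n=\lceil y^{-\tau-2}\rceil,\qquad\ell=\phi\,\Im z,\qquad K=\delta ny .\]
Together with \eqref{up}, this gives a line $y'$ in the strip on which $A^h$ is UH and
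\begin{equation}\label{good}
|L^h(y')-\phi y'|\le C\delta y,\qquad\log\|\Pi\|\le y^{-\tau-1}.
\end{equation}
By convexity, the slopes of $L^h$ on $[16h^p,h/32]$ differ from $\phi$ by at most $C\delta$. They belong to $2\pi\Z$ and $\delta$ is arbitrary. Hence $\phi\in2\pi\Z$, and for small $h$ all these slopes equal $\phi$.

As $p$ is arbitrary, for every $p$ and small $h$ we have
\begin{equation}\label{affine}
L^h(y)=\phi y+O(h^\infty),\qquad h^p\le y\le h/32 .
\end{equation}
By (G), $A^h$ is UH on all these lines, and $\Pi$ is holomorphic there.

\textbf{Step 2: a sharp upper bound.} Let $y_1=h^2$ and $\Omega=\{|\Im z-y_1|\le y_1/2\}$. The maximum principle between two lines satisfying \eqref{good} gives $\log\|\Pi\|\le h^{-C}$ on $\Omega$.

Holomorphic line bundles on an annulus are trivial. So near $\Omega$ we can write $\Pi=v\otimes v^*$, with a vector $v$ and a covector $v^*$ that are holomorphic and periodic. Let $f$ be harmonic in $\Omega$ with boundary values $\log|v|$, and put $\xi=\log|v|-f$. Both $\xi$ and $\log\|\Pi\|-\xi=\log|v^*|+f$ are subharmonic, and $\xi=0$ on the boundary. Hence $-h^{-C}\le\xi\le0$.

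The function
\[g=\log\|A^h|_{E^u}\|-\xi(\cdot+\alpha)+\xi\]
is harmonic. It is bounded by $C$ on the boundary, hence on $\Omega$. On the line $y_1$ its mean is $L^h(y_1)$ and its Fourier coefficients are $O(e^{-\pi|k|y_1})$. By the Diophantine condition, its Birkhoff sums differ from $nL^h(y_1)$ by at most $h^{-C}$. The same is then true of $\log\|A^h_n|_{E^u}\|$. With \eqref{adj} we get
\[F^h(n,y_1)\le nL^h(y_1)+h^{-C_2},\qquad\forall n\geq 1.\]
Put $y=h^{C_2+2}$. By \eqref{convex} and \eqref{affine},
\begin{equation}\label{sharp}
F^h(n,y')\le n\phi y'+b\log n+C,\qquad0\le y'\le3y,\quad1\le n\le h^{-p}.
\end{equation}

\textbf{Step 3: polynomial constants.} Apply Lemma \ref{crit} on the two strips of half-width $y/4$ centred on the lines $y/2$ and $2y$, with
\[n=\lceil y^{-\tau-2}\rceil,\qquad\ell=\phi\,\Im z,\qquad K=C\log(1/y).\]
Its upper bound is \eqref{sharp}. Its lower bound follows from \eqref{affine} and $F^h(3n,\cdot)\ge3nL^h$. We obtain two lines, one on each side of the line $y$, on which
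\[\log\|A^h_k(I-\Pi)\|+k\phi\,\Im z\le C\log(1/y),\qquad0\le k\le n .\]
The left side is subharmonic, so this also holds on the line $y$. Iterating, and using \eqref{adj} and $\phi\ge2\pi$, we get \eqref{dich} for $A^h$, with $e^{-3ny}$ in place of $e^{-2ny}$.

On this line, consider the norm
\[\sup_{k\ge0}e^{3ky}|A^h_k(I-\Pi)v|+\sup_{k\ge0}e^{3ky}|A^h_{-k}\Pi v|.\]
It is equivalent to $|v|$ within a factor $y^{-C}$. In it, $A^h$ expands $E^u$ and contracts $E^s$ by a factor $e^{3y}$ at each step. Since $\hat A-A^h=O(y^\infty)$, the usual cones persist and give \eqref{dich} for $\hat A$. Finally, every small $y$ is of the form $h^{C_2+2}$.
\end{proof}

\subsection{Construction of an invariant complex structure}

Call a smooth function on $0<y<y_0$ \textit{temperate} if each of its derivatives is $O(y^{-N})$ for some $N$. Call it \textit{flat} if each of its derivatives is $O(y^\infty)$. The product of a temperate function and a flat one is flat.

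\begin{lemma}\label{structure}
After changing $\hat A$ by a flat term and decreasing $y_0$, the cocycle is still UH on the lines $0<y<y_0$, and there is a smooth $sl(2,\C)$-valued map $\beta$ on $|y|<y_0$ such that
\begin{equation}\label{beta}
\bar\partial\hat A=\hat A\beta-\beta(\cdot+\alpha)\hat A,\qquad\beta(\bar z)=\overline{\beta(z)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal TX=\hat A^{-1}X(\cdot+\alpha)\hat A$ and $Q=2\Pi-I$, so that $\mathcal TQ=Q$. We must solve $(1-\mathcal T)\beta=Y$, where $Y=\hat A^{-1}\bar\partial\hat A$ is flat. A trace-free $X$ decomposes as
\[X=X^++X^-+\tfrac12\Tr(QX)Q,\qquad X^+=\Pi X(I-\Pi),\quad X^-=(I-\Pi)X\Pi,\]
and $\mathcal T$ respects this decomposition. By \eqref{dich}, $\mathcal T^nX^+$ and $\mathcal T^{-n}X^-$ decay like $y^{-C}e^{-ny}$. Summing geometric series, we get for the suprema on the line $y$
\[\|X\|\le y^{-C}\big(\|(1-\mathcal T)X\|+\|\Tr(QX)\|\big).\]
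Apply this to a derivative $X$ of $Q$. Differentiating $\mathcal TQ=Q$ and $\Tr Q^2=2$ expresses the right side through derivatives of lower order. By induction, $Q$ is temperate.

Thus $g=\Tr(\Pi Y)$ is flat. Let $m(y)$ be its mean on the line $y$, and let $\mu(y)=2i\int_0^ym$, so that $\bar\partial\mu=-m$. Replace $\hat A$ by $\hat Ae^{\mu Q}$. This is a flat change. It preserves $\Pi$, and it preserves \eqref{dich} with $e^{-ny}$ in place of $e^{-2ny}$. Since $\Pi(\bar\partial Q)\Pi=0$, it turns $g$ into $g-m$.

We may therefore assume that $g$ has zero mean on each line. By the Diophantine condition, $f-f(\cdot+\alpha)=g$ has a flat solution $f$. Put
\[\beta=\sum_{n\ge0}\mathcal T^nY^+-\sum_{n\ge1}\mathcal T^{-n}Y^-+fQ .\]
The matrix $\hat A_n(I-\Pi)$ is a product of $n$ translates of $\hat A(I-\Pi)$. By Leibniz' rule and \eqref{dich}, its derivatives of order $l$ are $O(y^{-C_l}n^le^{-ny})$. The same holds for $\hat A_{-n}\Pi$. So the series converge with all their derivatives, and $\beta$ is flat. Extend $\hat A$ and $\beta$ to $y\le0$ by reflection.
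\end{proof}

\subsection{Conjugation to a trigonometric polynomial}

\begin{proposition}\label{poly}
The cocycle $A$ is conjugated to a trigonometric polynomial $P$ which is UH on all lines $y>0$, with $L(P(\cdot+iy))=2\pi j|y|$ for some integer $j\ge1$. Moreover its projection $\Pi$, as a function of $\zeta=e^{2\pi iz}$ on $0<|\zeta|<1$, satisfies one of the following:
\begin{itemize}
\item[$(a)$] $\Pi$ extends holomorphically to $\zeta=0$;
\item[$(b)$] the entry $\Pi_{21}$ extends holomorphically to $\zeta=0$ and vanishes there.
\end{itemize}
\end{proposition}

\begin{proof}
The operator $\bar\partial+\beta$ makes the trivial $\C^2$-bundle on the annulus $|y|<y_0$ into a holomorphic bundle, since there is no integrability condition in one complex dimension. Its holomorphic sections are smooth. The determinant is holomorphic, because $\Tr\beta=0$. By \eqref{beta}, the map $(z,v)\mapsto(\bar z,\bar v)$ is a real structure, and $\hat A$ is a holomorphic automorphism over $z\mapsto z+\alpha$.

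On $0<y<y_0$, the bundles $E^u$ and $E^s$ are therefore holomorphic. Choose holomorphic sections of them with determinant $1$. In this frame the cocycle is $\diag(\lambda,\lambda^{-1})$, where $\lambda=e^{-2\pi ijz+f(z)}$, $j\in\Z$, and $f$ is holomorphic and periodic. Solving a cohomological equation, we may take $f$ constant. The exponent on the line $y$ is then $\Re f+2\pi jy$. It is positive, and it tends to $L(A)=0$ with $y$ by upper semicontinuity. Hence $\Re f=0$ and $j\ge1$.

Use this frame to glue the bundle to the trivial bundle on the disc $|\zeta|<1$. Use the reflected frame to do the same on $1<|\zeta|\le\infty$. We obtain a holomorphic bundle on the Riemann sphere, with trivial determinant and with a real structure over $\zeta\mapsto1/\bar\zeta$. The automorphism extends by the formula $\diag(\lambda,\lambda^{-1})$, and it is meromorphic at $0$ and $\infty$. The projection $\Pi$ extends holomorphically to $|\zeta|<1$.

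The sphere with this involution is the projective line over $\R$. The Birkhoff--Grothendieck theorem holds over any field \cite{HM}. So our bundle is isomorphic, with its real structure, to $\mathcal O(k)\oplus\mathcal O(-k)$ for some $k\ge0$.

Take the real section of $\mathcal O(2)$ which vanishes at $\zeta=0,\infty$. With the right sign, it has a square root $e(z)$, a section of $\mathcal O(1)$ over the $z$-plane, which is real on $\R$ and satisfies $e(z+1)=-e(z)$. The frame $(e^k,e^{-k})$ has a constant real determinant, which we normalize to $1$. On $\R$ this frame is a conjugation.

In this frame the automorphism is an entire periodic matrix $P$, real on $\R$ and meromorphic at $\zeta=0,\infty$. So $P$ is a trigonometric polynomial. If $k=0$ we have $(a)$. If $k>0$, then $\Pi_{21}$ is $\zeta^k$ times a holomorphic function, and we have $(b)$.
\end{proof}

\begin{remark}
The same gluing, with $\beta=0$, applies to any analytic cocycle which is UH on the lines $0<y<y_0$. By (G), every analytic NUH cocycle over a Diophantine rotation is thus analytically conjugated to a trigonometric polynomial.
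\end{remark}

\subsection{Instability}

\begin{proposition}\label{unstable}
The cocycle $P$ of Proposition \ref{poly} is not stable.
\end{proposition}

\begin{proof}
UH cocycles are homotopic to a constant. So if $P$ is not homotopic to a constant, the result follows from (D). Assume that it is.

For a trigonometric polynomial $X:\T\to sl(2,\R)$ put
\[\ell(X)=\Re\int\Tr(\Pi X)(\theta+i)\,d\theta .\]
We claim that $\ell\ne0$, and that $\ell(W)=0$ for some $W=JS$ with $S(\theta)$ symmetric and positive definite for all real $\theta$.

\textbf{Case $(a)$.} Write $\Pi=\sum_{n\ge0}\Pi_n\zeta^n$ and $(2\Pi_0-I)J=\Sigma+i\Sigma'$. The matrices $\Sigma,\Sigma'$ are real and symmetric, and $\det(\Sigma+i\Sigma')=-1$. For constant $S$ we have $\ell(JS)=\frac12\Tr(\Sigma S)$. To find $W$, it is enough to show that $\Sigma$ is zero or indefinite.

If it is neither, then after a real congruence and a change of sign, $\Sigma=\diag(1,\epsilon)$ with $\epsilon\in\{0,1\}$, and the determinant is still a negative real number. But with $\Sigma'=\left(\begin{smallmatrix}x_1&x_2\\x_2&x_3\end{smallmatrix}\right)$, the determinant is $\epsilon-x_1x_3+x_2^2+i(x_3+\epsilon x_1)$. When this is real it equals $\epsilon+\epsilon x_1^2+x_2^2\ge0$, a contradiction.

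Suppose now that $\ell=0$. Testing on single modes gives $\Pi_n=0$ for $n\ge1$, and $2\Pi_0-I=iJ'$ with $J'$ real and $(J')^2=-I$. Then $P$ commutes with $J'$, so it takes its values in a conjugate of $SO(2)$. Its eigenvalue on $E^u$ has winding number $-j\ne0$. This contradicts the homotopy assumption.

\textbf{Case $(b)$.} Write $\Pi_{21}=\sum_{n\ge1}p_n\zeta^n$. If $\Pi_{21}$ vanished identically, the first axis would be $E^u$ or $E^s$, and $P$ would be triangular. Its diagonal entries would be real and non-vanishing on $\T$, hence of winding number $0$. This contradicts $j\ge1$. So some $p_n$ is not zero.

For $f=c(1+\cos(2\pi n\theta+\gamma))$ with $c\ge0$ and $\gamma\in\R$, we have
\[\ell\big(J\diag(0,f)\big)=-\tfrac c2\,\Re(p_ne^{-i\gamma}).\]
This takes every real value. So $\ell\ne0$, and we can take $S=\diag(1,1+f)$. The claim is proved.

\medskip
Choose $V$ with $\ell(V)>0$, and let $P^{s,t}=Pe^{sV}e^{tW}$. For small $s,t$ this cocycle is UH on the line $1$, with slope $2\pi j$. By convexity and \eqref{dL},
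\begin{equation}\label{pos}
L(P^{s,t})\ge L(P^{s,t}(\cdot+i))-2\pi j=s\,\ell(V)+O(s^2+t^2).
\end{equation}
Put $\chi=\sqrt{\det S}$, and multiply $W$ by a constant so that $\chi\ge1$. The conjugation $(S/\chi)^{1/2}$ turns the factor $e^{tW}$ into $R_{t\chi}$. The cocycle $P=P^{s,0}e^{-sV}$ is not UH. So by Lemma \ref{cone}$(i)$, for every small $s>0$ there is $|t|\le Cs$ such that $P^{s,t}$ is not UH. By \eqref{pos}, it is NUH.
\end{proof}

\section{Proof of the main results}

Conjugations preserve $L$, uniform hyperbolicity and stability.

We first show that, for Diophantine $\alpha$, an almost reducible cocycle is stable. One of its conjugates lies in the interior of a neighbourhood given by (K). Any cocycle of this neighbourhood has conjugates converging uniformly to a constant. If the constant is hyperbolic, the cocycle is UH. Otherwise $L=0$, by upper semicontinuity. So the neighbourhood contains no NUH cocycle.

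\begin{proof}[Proof of Theorem \ref{class}]
If $\phi=0$, Proposition \ref{zero} gives $(i)$, and $A$ is stable by what precedes. If $\phi>0$, Propositions \ref{poly} and \ref{unstable} give $(ii)$ and show that $A$ is not stable.

It remains to see that $(i)$ and $(ii)$ cannot hold together. If they did, $P$ would be stable and of polynomial growth. We may take $P$ as its own almost analytic extension. Then \eqref{adm} forces $\lambda\ge2\pi j$, so the type of $P$ is positive. By the previous paragraph $P$ is not stable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A UH cocycle is stable, and it is conjugated to $\pm\diag(e^f,e^{-f})$ for some smooth $f$. Solving the cohomological equation for the Fourier truncations of $f$ shows that it is almost reducible. With Proposition \ref{liou}, this proves $(ii)$ and settles the non-Diophantine case.

Let $\alpha$ be Diophantine and let $A$ be stable. If $A$ is UH, the cohomological equation for $f$ has a smooth solution, so $A$ is conjugated to a constant. Otherwise $A$ has polynomial growth by Theorem \ref{growth}, and it is strongly almost reducible by Theorem \ref{class}. Finally, strong almost reducibility implies almost reducibility, which implies stability.
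\end{proof}

\section{Appendix}

\subsection{Perturbation of products}

\begin{lemma}\label{pert}
\begin{itemize}
\item[$(i)$] Let $M_k\in SL(2,\C)$ satisfy $\|M_k\cdots M_1\|\le K$ for $0\le k\le n$. Let $M'_k$ be matrices with $\|M'_k-M_k\|\le\eta$. Then
\[\|M'_n\cdots M'_1-M_n\cdots M_1\|\le K(e^{nK^2\eta}-1).\]
\item[$(ii)$] Let $M$ be a cocycle with $\|M_n\|_{\CC^0}\le Ke^{\eps n}$ for all $n\ge0$, where $\eps\ge0$. If $\|M'-M\|_{\CC^0}\le\eta$, then $\|M'_n\|_{\CC^0}\le Ke^{(\eps+K\eta)n}$ for all $n\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $(i)$, let $P_k,P'_k$ be the partial products. Then
\[P_k^{-1}P'_k=\big(I+P_k^{-1}(M'_k-M_k)P_{k-1}\big)P_{k-1}^{-1}P'_{k-1},\]
and the first factor is within $K^2\eta$ of $I$. For $(ii)$, use the norms $\sup_{n\ge0}e^{-\eps n}|M_n(\theta)v|$. In them, $M$ has norm at most $e^\eps$ and $M'-M$ has norm at most $K\eta$.
\end{proof}

\subsection{A criterion for uniform hyperbolicity}

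The next lemma is a finite-scale form of the domination argument of Avila, Jitomirskaya and Sadel \cite{AJS}. Its last step is the avalanche principle of Goldstein and Schlag \cite{GS}.

\begin{lemma}\label{crit}
There is an absolute integer $C_*$ with the following property. Let $\alpha$ be Diophantine, $w$ small, $n\ge w^{-\tau-1}$ and $K\ge1$. Let $M$ be an $SL(2,\C)$ cocycle holomorphic near $\Omega=\{|\Im z-y|\le w\}$, and let $\ell$ be an affine function of $\Im z$ with $n\ell\ge C_*K$ on $\Omega$. Suppose that
\[\log\|M_k\|\le k\ell+K\quad\text{on }\Omega,\qquad0\le k\le3n,\]
and that $\log\|M_{3n}(z_*)\|\ge3n\ell(z_*)-K$ for some $z_*$ on the line $y$. Then $\Omega$ contains a line on which $M$ is UH and
\[L\ge\ell-\frac{C_*K}{2n},\qquad\|M_k(I-\Pi)\|\le e^{C_*K-k\ell},\quad0\le k\le n .\]
\end{lemma}

\begin{proof}
The constants $c_1,c_2,\dots$ are absolute. In unitary bases adapted to $M_{3n}(z_*)$, one entry of $M_{3n}$ attains the norm at $z_*$. Divide it by a holomorphic function of modulus $e^{3n\ell+K}$. The quotient is bounded by $1$ on the disc $|z-z_*|\le w$, and has modulus at least $e^{-2K}$ at the centre.

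By Cartan's minimum modulus theorem \cite[Lecture 11]{L96}, its modulus is at least $e^{-c_1K}$ on $|z-z_*|\le w/2$, outside discs whose radii have sum at most $w/100$. So this bound holds on a horizontal segment of length $w/2$. We work on the line containing this segment.

For $z$ on the line, choose $0\le k\le n$ such that $z-k\alpha$ lies in the segment modulo $1$. For $0\le m\le2n$,
\[M_{3n}(z-k\alpha)=M_{3n-m-k}(z+m\alpha)\,M_m(z)\,M_k(z-k\alpha).\]
The upper bounds on the outer factors give $\log\|M_m(z)\|\ge m\ell-c_2K$.

Let $G=M_n$ and $\gamma=e^{-(c_2+4)K}$. Then
\[\|G(z+n\alpha)G(z)\|\ge7\gamma\,\|G(z+n\alpha)\|\,\|G(z)\|,\]
and $\|G\|\ge2/\gamma$ if $C_*$ is large. Measure distances between directions by the sine of the angle. Let $s(z)$ be the most contracted direction of $G(z)$, and let $u(z)$ be the image of the most expanded one. The last inequality shows that $u(z)$ is at distance at least $6\gamma$ from $s(z+n\alpha)$.

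A vector at distance at least $\gamma$ from $s(z)$ is expanded by a factor at least $\gamma\|G\|$. Its image is within $\|G\|^{-2}/\gamma\le\gamma$ of $u(z)$, hence at distance at least $5\gamma$ from $s(z+n\alpha)$. These vectors thus form a strictly invariant cone field, and $M$ is UH on the line.

The direction $E^u$ is at distance at least $5\gamma$ from $s$, and $E^s$ is at distance at most $\gamma$ from $s$. So $\|\Pi\|\le1/\gamma$ and $\|M_n|_{E^u}\|\ge e^{n\ell-c_3K}$, which gives the bound on $L$. The upper bound on $M_{n-k}$ then yields $\|M_k|_{E^u}\|\ge e^{k\ell-(c_3+1)K}$ for $k\le n$, and we conclude by \eqref{adj}.
\end{proof}

\end{document}
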